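\documentclass[reqno,oneside,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{conjecture}{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sph}{\mathbb S}
\newcommand{\de}{\,\mathrm{d}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\CA}{\mathcal A}
\newcommand{\CC}{\mathcal C}
\newcommand{\CE}{\mathcal E}
\newcommand{\CH}{\mathcal H}
\newcommand{\CM}{\mathcal M}
\newcommand{\RH}{\mathrm H}
\newcommand{\RL}{\mathrm L}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sech}{sech}
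\DeclareMathOperator{\sgn}{sgn}

\title[Free boundary minimal surfaces of large area]{Free boundary minimal surfaces of large area via homogenisation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the unit three-ball contains embedded free boundary minimal surfaces of genus at most $\gamma$ and area at least $2.84\sqrt\gamma$, for every large $\gamma$. They have connected boundary and first Steklov eigenvalue $1$. We also prove that $\sqrt\gamma$ is the exact order of the largest area among embedded free boundary minimal surfaces which a reflection group cuts into pieces of genus zero.

The surfaces have $n$ vertical mirrors and cross the vertical axis $k$ times. When $n$ and $k$ tend to infinity proportionally, a boundary homogenisation argument shows that their area is asymptotic to $2n\arctan(\pi k/2n)$. After normalisation they converge to an explicit stationary varifold which fills a solid region of the ball.
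\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The Steklov problem and the area of free boundary minimal surfaces}

A compact surface $\Omega$ in the closed unit ball $\B^3$, with $\del\Omega=\Omega\cap\Sph^2$, is a \emph{free boundary minimal surface} if its coordinate functions solve the Steklov problem
\[
\Delta u=0\quad\text{in }\Omega,\qquad \del_\nu u=\sigma u\quad\text{on }\del\Omega
\]
with $\sigma=1$. Its area and boundary length then satisfy $|\del\Omega|=2|\Omega|$. We write $\sigma_1(\Omega)$ for the first nonzero Steklov eigenvalue. This paper is about the size of
\[
\CA(\gamma):=\sup\big\{|\Omega|:\ \Omega\subset\B^3\text{ is an embedded free boundary minimal surface of genus}\le\gamma\big\}.
\]

The case $\gamma=0$ is understood. Girouard--Lagac\'e \cite{GL} used homogenisation to show that Kokarev's bound $\sigma_1|\del\Omega|\le8\pi$ from \cite{Kok} is sharp, and discovered in this way that the area can exceed $2\pi$. Karpukhin--Stern \cite{KS} showed that the maximising surfaces converge to $\Sph^2$. Chodosh--Gianocca \cite{CG} recently proved in genus zero the conjecture of Fraser--Li \cite{FL} that embedded free boundary minimal surfaces have $\sigma_1=1$. Hence $\CA(0)=4\pi$. See \cite{CO} for an account of these results.

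Much less is known in large genus. Fraser--Li \cite{FL} proved that an embedded free boundary minimal surface is connected and has $\sigma_1\ge1/2$. Thus
\begin{equation}\label{eq:FL}
|\Omega|\le\sigma_1(\Omega)\,|\del\Omega|,
\end{equation}
and \cite{Kok} gives $\CA(\gamma)\le8\pi(\gamma+1)$. No general eigenvalue bound can improve the order of this estimate, because the supremum of $\sigma_1|\del\Omega|$ over abstract surfaces of genus at most $\gamma$ grows linearly \cite{GL,HM}. In the other direction, the disk stackings of Carlotto--Schulz--Wiygul \cite{CSW} show that $\CA(\gamma)\to\infty$. They are obtained by gluing, with the genus taken sufficiently large in terms of the area, and do not come with a rate.

If $\Omega$ is invariant under a finite group $G\subset\mathrm O(3)$ generated by reflections, its \emph{chamber} is its intersection with the closure of one component of the complement of the mirrors. Let $\CA_0(\gamma)\le\CA(\gamma)$ be the supremum restricted to surfaces whose chamber has genus zero for some such $G$. This class contains all surfaces of genus zero, the disk stackings, and the surfaces of every topological type found by Karpukhin--Kusner--McGrath--Stern \cite{KKMS}. Our main result determines the order of growth of $\CA_0$.

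\begin{theorem}\label{thm:main}
Let $c_0:=2\sqrt\pi\max_{0<\vartheta<\pi/2}\vartheta/\sqrt{\tan\vartheta}=2.84\ldots$ As $\gamma\to\infty$,
\[
(c_0-o(1))\sqrt\gamma\ \le\ \CA_0(\gamma)\ \le\ 88\pi\sqrt{\gamma+1}.
\]
In particular $\CA(\gamma)\ge(c_0-o(1))\sqrt\gamma$. The lower bound is obtained from surfaces with connected boundary and $\sigma_1=1$.
\end{theorem}

\subsection{Homogenisation of free boundary minimal surfaces}

We write points of $\R^3=\C\times\R$ as $(w,z)$, with $w=x+iy$. Let $G_n$ be the group of order $2n$ generated by the reflections in two planes which meet at angle $\pi/n$ along the $z$-axis. The lower bound comes from the following two-parameter family.

\begin{prop}\label{prop:family}
For all $n\ge3$ and $k\ge2$ there is an embedded $G_n$-invariant free boundary minimal surface $\Omega_{n,k}\subset\B^3$ whose chamber is a disk, which meets the $z$-axis in $k$ points, and which has $\sigma_1(\Omega_{n,k})=1$. If $k$ is odd, it has connected boundary and genus $(n-1)(k-1)/2$. If $k$ is even, it has $n$ boundary components and genus $(n-1)(k-2)/2$.
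\end{prop}

Surfaces of these types appear in \cite{FS,FPZ} for $k=2$, in \cite{KW,CFS} for $k=3$, and in \cite{CSW} for any $k$ once $n$ is sufficiently large in terms of $k$. We need the regime $n\asymp k$, in which the surfaces are not close to any finite union of smooth ones.

For $0<\vartheta<\pi/2$, let $V_\vartheta$ be the two-dimensional varifold whose weight is the measure
\[
\frac{\de x\de y\de z}{2\pi\max(|w|,\cos\vartheta)}\qquad\text{on }\B^3\cap\{|z|<\sin\vartheta\},
\]
and whose plane at $(w,z)$ is horizontal if $|w|<\cos\vartheta$, and is the plane through the $z$-axis if $|w|>\cos\vartheta$. Its mass is $\vartheta$.

\begin{theorem}\label{thm:homo}
Let $n,k\to\infty$ with $k/n\to t\in(0,\infty)$, and set $\vartheta=\arctan(\pi t/2)$. Then $\frac1{2n}\Omega_{n,k}$ converges to $V_\vartheta$ in the sense of varifolds, and
\[
|\Omega_{n,k}|=(1+o(1))\,2n\arctan\frac{\pi k}{2n}.
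\]
\end{theorem}

Thus $\Omega_{n,k}$ looks like $k$ horizontal disks inside a cylinder and $2n$ vertical fins outside it. The mechanism is the following. The boundary of the chamber switches $k$ times between two mirrors, and each switch costs an energy of about $(\pi/n)|w|^2$. In the limit these costs add up to a Robin term, in the way that the strange term of Cioranescu--Murat \cite{CM} arises from small holes.

\begin{remark}
The idea of producing embedded minimal surfaces by optimising an eigenvalue under reflection symmetry is due to Karpukhin--Kusner--McGrath--Stern \cite{KKMS}, following Fraser--Schoen \cite{FS}. In our setting it reduces to a finite-dimensional maximisation, which we carry out directly. The embeddedness argument of \cite{KKMS} concerns surfaces which a single reflection cuts into halves of genus zero. Such surfaces have bounded area, so we use a different argument, based on the Gauss map. Closed minimal surfaces in $\Sph^3$ with a similar shape were found by Lawson \cite{Law}.
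\end{remark}

\subsection{Isoperimetric inequalities}

The upper bound in Theorem \ref{thm:main} is the case $\gamma_0=0$ of the next result. The number of boundary components is arbitrary.

\begin{theorem}\label{thm:upper}
Let $\Omega\subset\B^3$ be an embedded free boundary minimal surface of genus $\gamma$, invariant under a finite reflection group, with chamber of genus $\gamma_0$. Then
\[
|\Omega|\le88\pi\sqrt{(\gamma+1)(\gamma_0+1)}.
\]
\end{theorem}

For the trivial group this is again a linear bound. We have not been able to remove the symmetry assumption, so the order of $\CA(\gamma)$ itself is left open, as is the Fraser--Li conjecture.

\begin{conjecture}
There is a constant $C$ such that $\CA(\gamma)\le C\sqrt{\gamma+1}$ for all $\gamma$.
\end{conjecture}

\subsection*{Plan of the paper}
In Section \ref{sec:constr} we attach an energy to each configuration of $k$ points on a segment. In Section \ref{sec:max} we maximise it and obtain a conformal map. Section \ref{sec:emb} shows that this map is an embedding. Theorem \ref{thm:homo} is proved in Section \ref{sec:homo}, and Theorems \ref{thm:upper} and \ref{thm:main} in Section \ref{sec:iso}. The equality $\sigma_1=1$, which is not used elsewhere, is proved in Section \ref{sec:sigma}.

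\section{The variational construction}\label{sec:constr}

\subsection{Notation}

Fix $n\ge3$ and let $\alpha=\pi/2n$. Let $S=\{|\arg w|\le\alpha\}\cup\{0\}$ and $L_\pm=\R e^{\pm i\alpha}$. We take $G_n$ to be generated by the reflections $s_\pm$ in the planes $L_\pm\times\R$. The parameter domain is the half-disk
\[
D=\{\zeta=\xi+i\eta:\ |\zeta|<1,\ \xi>0\}.
\]
Its boundary consists of an open semicircle $\Gamma$, an open diameter $J$, and the points $\pm i$. We write $\CE(X)=\int_D|\nabla X|^2$.

We use the following standard fact, which we call the \emph{ground state principle}. Consider a mixed problem on a connected Lipschitz surface, with the condition $\del_\nu f=\beta f$, $\beta>0$, on one part of the boundary and Dirichlet or Neumann conditions on the rest. If it has a nonnegative harmonic solution $f\not\equiv0$, then $\int|\nabla h|^2\ge\int\beta h^2\de s$ for all $h\in\RH^1$ satisfying the Dirichlet condition, with equality only for multiples of $f$. Indeed, the lowest eigenvalue is simple, and its positive eigenfunction is not orthogonal to $f$.

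\subsection{The energy of a configuration}

For $k\ge0$, the set of \emph{configurations} is the compact simplex
\[
\CC_k=\{a=(a_1,\dots,a_k):\ -1\le a_1\le\dots\le a_k\le1,\quad a_{k+1-j}=-a_j\}.
\]
A configuration is \emph{regular} if all these inequalities are strict. We call the points $ia_j$ \emph{marked}. Any other point $i\eta\in J$ is given the \emph{colour}
\[
\eps(\eta)=(-1)^{\#\{j\,:\,a_j>\eta\}}.
\]
Note that $\eps(-\eta)=(-1)^k\eps(\eta)$. Accordingly, let $\tau(w,z)=(w,-z)$ if $k$ is even and $\tau(w,z)=(\bar w,-z)$ if $k$ is odd. Define
\begin{align*}
\CH_a&=\{X=(w,z)\in\RH^1(D;\R^3):\ X(\bar\zeta)=\tau X(\zeta),\ \ w(i\eta)\in L_{\eps(\eta)}\text{ for a.e. }\eta\},\\
\CM_a&=\{X\in\CH_a:\ |X|=1\text{ a.e. on }\Gamma\},\qquad\qquad E(a)=\inf_{X\in\CM_a}\CE(X).
\end{align*}
The map $(w,z)=(\xi,\eta)$ belongs to $\CM_a$, so $E(a)\le\pi$. The infimum is attained, by compactness of the trace. Exchanging the two colours does not change it, as one sees by replacing $w$ with $\bar w$.

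We call a minimiser \emph{normalised} if $|X|\le1$, $w\in S$ and $\eta z\ge0$. Normalised minimisers exist. To see this, first project a minimiser onto the unit ball and replace $z$ with $\sgn(\eta)|z|$. Then compose $w$ with $\rho e^{i\theta}\mapsto\rho e^{ip(\theta)}$, where $p$ is continuous, $\pi$-periodic, equal to the identity on $[-\alpha,\alpha]$ and affine on $[\alpha,\pi-\alpha]$. This map is $1$-Lipschitz, preserves the modulus, commutes with conjugation and sends each $L_\pm$ into itself.

Now let $a$ be regular and $k\ge1$. Glue copies $\{g\}\times\overline D$, $g\in G_n$, by identifying $(g,\zeta)$ with $(gs_\pm,\zeta)$ whenever $\zeta$ lies in the closure of an arc of colour $\pm$. The result is a connected compact Riemann surface with boundary $M_a$. Charts are given by Schwarz reflection along the arcs, and by $(\zeta-ia_j)^{1/n}$ at the marked points. Counting cells gives
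\begin{equation}\label{eq:euler}
\chi(M_a)=1-(n-1)(k-1).
\end{equation}
The two extreme arcs of $J$ have different colours if $k$ is odd, and then $\del M_a$ is connected. If $k$ is even, $\del M_a$ has $n$ components.

The finite group generated by $G_n$ and $\tau$ acts on $M_a$, with $\tau[g,\zeta]=[\tau g\tau,\bar\zeta]$. We identify elements of $\CH_a$ with equivariant maps in $\RH^1(M_a;\R^3)$. For each of the $n$ reflections $s\in G_n$, let $\ell_s$ be the unit linear function on $\C$ which vanishes on its mirror and is nonnegative on $S$. The fixed set of $s$ cuts $M_a$ into two connected halves. Let $M_a^s$ be the half which contains $D$, the fixed set being excluded.

\begin{lemma}\label{lem:min}
Let $a$ be regular, $k\ge1$, and let $X=(w,z)$ be a normalised minimiser.
\begin{enumerate}
\item The map $X$ is harmonic and smooth up to the boundary on $M_a$, and $\del_\nu X=\beta X$ on $\del M_a$ with $\beta>0$. In particular $E(a)=\int_\Gamma\beta\de s$.
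\item For each reflection $s$, we have $\ell_s(w)>0$ on $M_a^s$.
\item The form $Q(Y)=\CE(Y)-\int_\Gamma\beta|Y|^2\de s$ is nonnegative on $\CH_a$.
\item Every minimiser is one of the maps $(\pm w,\pm z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $V\in\RH^1\cap\RL^\infty$ be equivariant. If $V$ vanishes on the boundary, we use the variation $X+tV$. In general we use $(X+tV)(1+2tX\cdot V+t^2|V|^2)^{-1/2}$. By averaging over the group, the resulting first variation identities hold for all $V$, equivariant or not. Hence $X$ is harmonic, and $\int_{M_a}\nabla X\cdot\nabla V=0$ whenever $V\cdot X=0$ on $\del M_a$. A map in $\RH^1$ from a compact surface to the ball which sends the boundary to the sphere and has this property is smooth up to the boundary \cite{Sch,LP}. Thus $\del_\nu X=\beta X$. The only constant in $\CH_a$ is $0$, so $X$ is not constant, and $\beta=\frac12\del_\nu|X|^2>0$ by Hopf's lemma.

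(2) Since $z$ is odd, $|w(1)|=1$. Because $n\ge3$, a nonzero equivariant map into $\C$ cannot take its values in a line. So $\ell_s(w)$ is a nontrivial nonnegative solution on $M_a^s$. It is positive in the interior by the maximum principle, and on $\del M_a\cap M_a^s$ by Hopf's lemma.

(3) Let $Y=(v,h)\in\CH_a$, so that $Q(Y)=Q(v,0)+Q(0,h)$. The function $\ell_s(v)$ is odd under $s$, and $|v|^2=\frac2n\sum_s\ell_s(v)^2$. The ground state principle on the halves $M_a^s$ gives $Q(v,0)\ge0$. In the case of equality, $\ell_s(v-cw)=0$ for some $s$ and some $c\in\R$, and so $v=cw$.

If $z\not\equiv0$, the same principle on $D\cap\{\eta>0\}$ gives $Q(0,h)\ge0$, with equality only for multiples of $z$. If $z\equiv0$, take $h$ smooth and odd. The map $(\sqrt{1-t^2h^2}\,w,\,th)\in\CM_a$ has energy $E(a)+t^2Q(0,h)+o(t^2)$, so again $Q(0,h)\ge0$.

(4) Let $Y=(v,h)$ be a minimiser. It is bounded, since projecting onto the ball cannot lower its energy, and it is smooth as in (1). We have $Q(Y)=0$, so $v=cw$, and evaluating at $\zeta=1$ gives $c=\pm1$. Thus $h^2=z^2$ on $\Gamma$. If $z\equiv0$, then $h\equiv0$ by harmonicity. Otherwise $h$ is a multiple of $z$, and $h=\pm z$.
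\end{proof}

We denote the normalised minimiser by $X_a$. Applying (2) to $s_\pm$ shows that
\begin{equation}\label{eq:position}
w(D\cup\Gamma)\subset\operatorname{int}S,\qquad\text{and $w$ vanishes in $\overline D$ only at the marked points.}
\end{equation}

\section{Analytic properties of maximal configurations}\label{sec:max}

We now maximise $E$ over $\CC_k$.

\begin{lemma}\label{lem:usc}
The function $E$ is upper semicontinuous on $\CC_k$.
\end{lemma}

\begin{proof}
Let $X=(w,z)$ be a normalised minimiser for $a\in\CC_k$. An element of $\CM_a$ whose first component vanishes near the marked points lies in $\CM_{a'}$ for all $a'$ close to $a$. So it is enough to modify $X$ in this way at arbitrarily small cost.

Near the marked points in $J$, we multiply $w$ by a symmetric logarithmic cutoff function. Near $i$, we replace $X$ with
\[
\Big(w\cos\phi,\ \sqrt{z^2+|w|^2\sin^2\phi}\Big),
\]
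where $\phi$ is a logarithmic cutoff function with small support and equal to $\pi/2$ near $i$. This preserves $|X|$ and adds at most $\int|\nabla\phi|^2$ to the energy. We make the symmetric change near $-i$.
\end{proof}

The next lemma shows that creating a new arc increases the energy.

\begin{lemma}\label{lem:strict}
For every regular $a\in\CC_k$ there is a regular $a'\in\CC_{k+2}$ with $E(a')>E(a)$.
\end{lemma}

\begin{proof}
If $k=0$ then $E(a)=0$ and any regular $a'$ will do. Let $k\ge1$. By a M\"obius map, identify a neighbourhood of $i$ in $D$ with a quarter-disk $B_{r_0}$ with polar coordinates $(r,\varphi)$. We take it disjoint from the real axis and from the marked points. Let $a^\delta\in\CC_{k+2}$ be obtained by reversing the colour on $J\cap\{r<\delta\}$ and on its mirror image, and let $Y=Y_\delta$ be the normalised minimiser for this colouring. Suppose that $E(a^\delta)\le E(a)$ along a sequence $\delta\to0$. Constants below do not depend on $\delta$.

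Put $e(r)=\int_{B_r}|\nabla Y|^2$ and $T(r)=\int_0^{\pi/2}|\del_\varphi Y(r,\varphi)|^2\de\varphi$. We claim that
\begin{equation}\label{eq:morrey}
e(r)\le C\,T(r)\le C\,re'(r)\qquad\text{for a.e. }r\in(\delta,r_0).
\end{equation}
As $e\le\pi$, we may assume that $T(r)$ is small. The curve $Y(r,\cdot)$ has one end on $\Sph^2$ and the other on the plane $\Pi=L_+\times\R$. It therefore stays within distance $C\sqrt{T(r)}$ of a point $p\in\Sph^2\cap\Pi$. Choose a chart of $\R^3$ centred at $p$ in which $\Sph^2$ and $\Pi$ are coordinate planes, and extend $Y(r,\cdot)$ to $B_r$ homogeneously of degree one in this chart. The extension has energy at most $CT(r)$. Using it in place of $Y$ in $B_r$, and symmetrically near $-i$, produces an element of $\CM_a$. Hence $E(a)\le E(a^\delta)-2e(r)+2CT(r)$, which proves \eqref{eq:morrey}.

It follows that $e(r)\le Cr^{2\kappa}$ on $[\delta,r_0]$ for some $\kappa>0$. Let $m(r)\in\C$ be the mean over $B_r$ of the first component of $Y$. On $J\cap\del B_{2\delta}$, this component lies in $L_-$ on one half and in $L_+$ on the other. The trace and Poincar\'e inequalities therefore give $|m(2\delta)|\le C\delta^\kappa$. Summing the Poincar\'e inequality over dyadic radii, we get $|m(r)|\le Cr^\kappa$ on $[2\delta,r_0]$.

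Any weak limit of $Y_\delta$ is a normalised minimiser for $a$, so it equals $X_a$. Its first component must then vanish at $i$, which contradicts \eqref{eq:position}.
\end{proof}

\begin{prop}\label{prop:conf}
For $k\ge1$, the maximum $E_{n,k}:=\max_{\CC_k}E$ is attained at a regular configuration $a$, and $X_a$ is weakly conformal.
\end{prop}

\begin{proof}
The maximum exists by Lemma \ref{lem:usc}. Adding the entries $\pm1$ to a configuration shows that $E_{n,k}\le E_{n,k+2}$. Up to exchanging colours, an irregular configuration in $\CC_k$ has the same colouring as a regular one in $\CC_{k'}$, where $k'\le k-2$ has the parity of $k$. By Lemma \ref{lem:strict} its energy is less than $E_{n,k'+2}\le E_{n,k}$. So a maximiser $a$ is regular.

Let $Z$ be a smooth vector field on $\overline D$ which is tangent to the boundary, vanishes near $\pm i$ and satisfies $Z(\bar\zeta)=\overline{Z(\zeta)}$. Its flow $\phi_t$ moves $a$ to a configuration $a_t$, and $E(a_t)$ is the minimum over $Y\in\CM_a$ of
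\[
\CE(Y\circ\phi_t^{-1})=\CE(Y)+t\,\dot\CE(Y)+O(t^2)\,\CE(Y).
\]
Here $\dot\CE(Y)$ is a fixed nonzero multiple of $\Re\int_D(Y_\zeta\cdot Y_\zeta)Z_{\bar\zeta}$. Let $Y_t$ attain this minimum. Then
\[
E(a)\ge E(a_t)\ge E(a)+t\,\dot\CE(Y_t)-Ct^2 .
\]
As $t\to0$ we have $\CE(Y_t)\to E(a)$, so $Y_t$ subconverges strongly to a minimiser for $a$. By Lemma \ref{lem:min}(4), $\dot\CE$ takes the same value on all minimisers. Using both signs of $t$ gives $\dot\CE(X_a)=0$. By the symmetry of $X_a$, this also holds without the symmetry assumption on $Z$.

Map $D$ conformally onto a horizontal strip, sending $\pm i$ to its ends, and let $H$ be the Hopf differential of $X_a$ in this coordinate. It is holomorphic and integrable. The identity just proved says that its Schwarz reflection across either boundary line is weakly holomorphic. So $H$ extends to an entire periodic function which is integrable on a period strip. It tends to zero at both ends by the mean value property, and therefore $H=0$.
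\end{proof}

\section{Embeddedness}\label{sec:emb}

In this section $k\ge2$, the configuration $a$ is given by Proposition \ref{prop:conf}, and $X=X_a=(w,z)$. We use polar coordinates $\zeta=re^{i\varphi}$. On an open arc of $J$ of colour $\pm$, reflection symmetry and Hopf's lemma for $\ell_{s_\pm}(w)$ give
\begin{equation}\label{eq:wall}
z_\xi=0,\qquad w_\xi\ne0,\qquad\arg w_\xi=\mp(\tfrac\pi2-\alpha).
\end{equation}
Between two consecutive marked points, $w$ moves on a line and returns to $0$, so $w_\eta$ vanishes somewhere. At such a point $|z_\eta|=|w_\xi|>0$ by conformality. Hence $z\not\equiv0$.

Extend $z$ evenly across $J$. The marked points are removable singularities, so $z$ is harmonic in the unit disk and smooth on its closure. Let $U=z^*+iz$ be holomorphic.

\begin{lemma}\label{lem:U}
The derivative $U'$ does not vanish on $\overline D$. It is positive on $\overline J$ and on $[0,1]$.
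\end{lemma}

\begin{proof}
The harmonic function $\Im(\zeta U')=r\del_rz$ is odd in $\eta$. On the open upper semicircle it equals $\beta z$, which is positive by Hopf's lemma. So it is positive wherever $\eta>0$, and Hopf's lemma gives $(\zeta U')'>0$ on $(-1,1)$. Thus the only zero of $\zeta U'$ in the closed disk is a simple zero at the origin, and $U'>0$ on $[-1,1]$. On $\overline J$, the function $U'=z_\eta$ is real and has no zeros, so it is positive.
\end{proof}

Hence $U$ is a local conformal coordinate, and $X$ is an immersion away from the marked points. Conformality reads $(2\del_Uw)(2\del_U\bar w)=1$. We can therefore write $2\del_Uw=e^{\omega+i\psi}$, where $\omega+i\psi$ is holomorphic in $D$ and smooth on $\overline D$ minus the marked points. The coordinate vectors and a unit normal are
\begin{equation}\label{eq:frame}
X_{z^*}=(\cosh\omega\,e^{i\psi},\,0),\qquad X_z=(i\sinh\omega\,e^{i\psi},\,1),\qquad N=(i\sech\omega\,e^{i\psi},\,-\tanh\omega).
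\end{equation}
So $\psi$ is the direction of the horizontal sections of the surface.

\begin{lemma}\label{lem:psi}
The map $X\colon M_a\to\B^3$ is an immersion, and a suitable branch of $\psi$ satisfies $|\psi|\le\frac\pi2-\alpha$.
\end{lemma}

\begin{proof}
Let $\zeta_j$ be a marked point, and suppose that the arc above it has colour $+$. The chart $u=(\zeta-\zeta_j)^{1/n}$ of $M_a$ is $G_n$-equivariant. The differential of $w$ at $u=0$ commutes with $G_n$, so it is a real scalar. This scalar is positive, by Hopf's lemma for $\ell_s(w)$. Thus $X$ is an immersion at $\zeta_j$, and
\[
e^{\omega+i\psi}=c\,(\zeta-\zeta_j)^{1/n-1}(1+o(1)),\qquad c>0.
\]
If the arc above $\zeta_j$ has colour $-$, the same holds for $\bar w$ and $e^{-\omega-i\psi}$. Combining this with \eqref{eq:wall}, we can choose the branch so that $\psi=\mp(\frac\pi2-\alpha)$ on all arcs of colour $\pm$, and $\limsup|\psi|\le\frac\pi2-\alpha$ at each marked point.

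Next we show that $|\psi(1)|\le\pi/2$. If $k$ is odd, then $w$ is real on $(0,1]$, so $\psi\in\pi\mathbb Z$ there. The expansion at the marked point $0$ then gives $\psi=0$ on $(0,1]$.

If $k$ is even, then $w_z=0$ on $[0,1]$, so $\omega=0$ there. By \eqref{eq:frame}, a point of $(0,1)$ with $|\psi|=\pi/2$ would be a critical point of $x=\Re w$. Now $\del_\nu x=\beta x>0$ on $\Gamma$, and $\del_\nu x<0$ on the arcs of $J$ by \eqref{eq:wall}. So the harmonic conjugate of $x$, which is continuous on $\overline D$, is strictly monotone on $\Gamma$ and on $J$. It takes each value at most twice on $\del D$, and by Rad\'o's lemma it has no critical point in $D$. Since $|\psi(0)|<\pi/2$, we again get $|\psi(1)|\le\pi/2$.

Suppose now that $\sup|\psi|>\frac\pi2-\alpha$. By the maximum principle the supremum is attained at some $p\in\Gamma$. There $\del_\varphi\psi=0$, and $\del_\varphi\omega=-\del_r\psi\neq0$ by Hopf's lemma. Along $\Gamma$ the vector $X=\del_rX/\beta$ is tangent to the surface, so $N\cdot X=0$. Differentiating along $\Gamma$ gives $\del_\varphi N\cdot X=0$. By \eqref{eq:frame}, at $p$ we have
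\[
\del_\varphi N=-\sech^2\omega\,(\del_\varphi\omega)\,X_z .
\]
Thus $X(p)$ is orthogonal to both $N$ and $X_z$, which means that $X(p)=\pm(e^{i\psi},0)$. In particular $z(p)=0$, so $p=1$. Moreover $\psi(1)\equiv\arg w(1)$ modulo $\pi$. As $|\arg w(1)|<\alpha$ and $|\psi(1)|\le\pi/2$, we get $|\psi(1)|<\alpha<\frac\pi2-\alpha$, a contradiction.
\end{proof}

\begin{prop}\label{prop:emb}
The map $X$ embeds $M_a$ onto a free boundary minimal surface $\Omega_{n,k}$, and
\begin{equation}\label{eq:area}
|\Omega_{n,k}|=n\,E_{n,k}.
\end{equation}
\end{prop}

\begin{proof}
On $\Gamma$, Lemma \ref{lem:psi} and \eqref{eq:position} give $|\psi-\arg w|<\pi/2$. Hence $\del_rX\cdot X_{z^*}=\beta X\cdot X_{z^*}>0$, that is, $\del_\varphi z=\del_rz^*>0$. So $z$ increases from $-i$ to $i$, with positive derivative, along both $\Gamma$ and $J$. It has no critical points and no closed level curves. Therefore each level set of $z$ in $\overline D$ is one of the points $\pm i$ or a single arc from $J$ to $\Gamma$. Along such an arc $x$ is strictly monotone, because $x_{z^*}=\cosh\omega\cos\psi>0$. Thus $X$ is injective on $\overline D$.

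The wedge $S\times\R$ meets each orbit of $G_n$ exactly once. By \eqref{eq:position}, the stabiliser of $X(\zeta)$ equals the stabiliser of $\zeta\in\overline D\subset M_a$. So $X$ is injective on $M_a$. It is a conformal harmonic immersion, with $|X|<1$ in the interior and $\del_\nu X$ parallel to $X$ on the boundary. Each of the $2n$ copies of $D$ contributes area $E_{n,k}/2$.
\end{proof}

Together with \eqref{eq:euler}, this proves all of Proposition \ref{prop:family} except for the value of $\sigma_1$.

\section{The homogenisation limit}\label{sec:homo}

Throughout this section $n,k\to\infty$ with $k/n\to t\in(0,\infty)$. We set $\vartheta=\arctan(\pi t/2)$ and $R=\cos\vartheta$, so that
\begin{equation}\label{eq:balance}
\pi tR=2\sin\vartheta .
\end{equation}
There is a conformal map from $D$ onto the circular segment
\[
D_\vartheta=\{\xi+i\eta:\ \xi^2+\eta^2<1,\ \xi>R\}
\]
which commutes with conjugation, and which sends $J$ to the chord $J_\vartheta$ and $\Gamma$ to the arc $\Gamma_\vartheta$. We use it to transplant configurations and maps to $D_\vartheta$. From now on $\xi$ and $\eta$ are the coordinates on $D_\vartheta$.

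For $h$ odd in $\eta$, let $q(h)=\int_{D_\vartheta}|\nabla h|^2-\int_{\Gamma_\vartheta}h^2\de s$. By the ground state principle $q(h)\ge0$, with equality exactly for multiples of $\eta$. Given $(w,z)\in\CM_a$, write $w=\xi v$. We have $\del_\nu\xi=\xi$ on $\Gamma_\vartheta$ and $\del_\nu\xi=-1$ on $J_\vartheta$, and $\Gamma_\vartheta$ has length $2\vartheta$. Integration by parts therefore gives
\begin{equation}\label{eq:split}
\CE(w,z)=2\vartheta+q(z)+\int_{D_\vartheta}\xi^2|\nabla v|^2-R\int_{J_\vartheta}|v|^2\de\eta .
\end{equation}

We need two lemmas. The first measures the cost of one change of colour.

\begin{lemma}\label{lem:cell}
Let $B$ be a half-disk of radius $r$ with diameter $I$. If $v\in\RH^1(B;\C)$ lies in $L_+$ on one half of $I$ and in $L_-$ on the other, then
\[
\int_I|v|^2\le2r\Big(\sqrt{n/\pi}+C\Big)^2\int_B|\nabla v|^2,
\]
where $C$ is an absolute constant.
\end{lemma}

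\begin{proof}
We may take $r=1$ and use polar coordinates $(\rho,\varphi)$. Repeated reflection extends $v(\rho,\cdot)$ to a $G_n$-equivariant function on a circle of length $2\pi n$. This function has mean zero, so $\int|v_\varphi|^2\de\varphi\ge n^{-2}\int|v|^2\de\varphi$ by Wirtinger's inequality. Consequently
\[
\int_B|\nabla v|^2\ge\iint\Big(|v_\rho|^2+\frac{|v|^2}{n^2\rho^2}\Big)\rho\de\rho\de\varphi\ge\frac1n\iint\del_\rho|v|^2\de\rho\de\varphi=\frac1n\int|v(1,\varphi)|^2\de\varphi .
\]
So the root mean square of $v$ on the semicircle is at most $\sqrt{n/\pi}\,\|\nabla v\|_{\RL^2}$. By the trace and Poincar\'e inequalities, it differs from the root mean square on $I$ by at most $C\|\nabla v\|_{\RL^2}$.
\end{proof}

The second lemma provides a corrector for an arbitrary configuration.

\begin{lemma}\label{lem:corr}
For any choice of regular configurations $a\in\CC_k$, there are maps $Y_n=(\xi W_n,\eta)\in\CM_a$ with $\CE(Y_n)\to2\vartheta$.
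\end{lemma}

\begin{proof}
We define $W_n$ on the half-disk $D$. Let $\eps_j=\pm1$ be the colour just above $ia_j$, and set
\[
\Lambda(\zeta)=ic+\sum_{j=1}^k\eps_j\log\frac{\zeta-ia_j}{1+ia_j\zeta},\qquad W_n=\exp\frac{-|\Re\Lambda|+i\Im\Lambda}{n}.
\]
Along $J$, the function $\Im\Lambda$ is piecewise constant and jumps by $\pi\eps_j$ at $ia_j$. So we can choose $c\in\R$ such that $\Im\Lambda=\pm\pi/2$ on the arcs of colour $\pm$. On $\Gamma$ we have $\Re\Lambda=0$, so $\Im\Lambda$ satisfies the Neumann condition there. It follows that $|\Im\Lambda|\le\pi/2$, that $\Im\Lambda(\bar\zeta)=(-1)^k\Im\Lambda(\zeta)$, and that $|\Re\Lambda|$ is even. Hence $Y_n\in\CM_a$.

The function $b=e^\Lambda$ is rational of degree $k$. The measure $e^{-2|\log|b||/n}|b'/b|^2$ is invariant under reflection in the imaginary axis and in the unit circle. Its integral over the Riemann sphere is $k\cdot2\pi\int_\R e^{-2|u|/n}\de u=2\pi kn$. Therefore
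\[
\int_D|\nabla W_n|^2=\frac2{n^2}\cdot\frac{2\pi kn}4=\frac{\pi k}n\longrightarrow\pi t .
\]
By reflection across $\Gamma$, the function $\Lambda$ is holomorphic on the right half-plane, with $|\Im\Lambda|\le\pi/2$ and $\Re\Lambda(1)=0$. So it is locally bounded there, uniformly in $a$ and $k$. Thus $W_n\to1$ and $\nabla W_n\to0$ locally uniformly on $D\cup\Gamma$.

Now transplant $W_n$ to $D_\vartheta$. Its energy concentrates on the closed chord, where $\xi=R$, so $\int\xi^2|\nabla W_n|^2\to R^2\pi t$. Also $W_n\to1$ weakly in $\RH^1(D_\vartheta)$, so $\int_{J_\vartheta}|W_n|^2\to2\sin\vartheta$. The lemma follows from \eqref{eq:split} and \eqref{eq:balance}.
\end{proof}

\begin{prop}\label{prop:energy}
We have $E_{n,k}\to2\vartheta$.
\end{prop}

\begin{proof}
Lemma \ref{lem:corr} gives $\limsup E_{n,k}\le2\vartheta$. For the converse, fix $0<h<\sin\vartheta$. Divide $J_\vartheta\cap\{|\eta|<h\}$ into $k$ equal intervals and mark their midpoints. For large $k$, the half-disks on these intervals are disjoint subsets of $D_\vartheta$. By \eqref{eq:balance}, the constant in Lemma \ref{lem:cell} satisfies
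\[
\frac{2h}k\Big(\sqrt{n/\pi}+C\Big)^2\longrightarrow\frac{2h}{\pi t}<R .
\]
Let $(\xi v,z)$ be the normalised minimiser for this configuration. For large $n$,
\[
R\int_{J_\vartheta\cap\{|\eta|<h\}}|v|^2\le R^2\int_{D_\vartheta}|\nabla v|^2\le\int_{D_\vartheta}\xi^2|\nabla v|^2 .
\]
On the rest of the chord we use $|v|\le1/R$. Then \eqref{eq:split} gives $E_{n,k}\ge2\vartheta-2(\sin\vartheta-h)/R$. Let $h\to\sin\vartheta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:homo}]
The formula for the area follows from Proposition \ref{prop:energy} and \eqref{eq:area}. It remains to identify the limit varifold, and we may pass to subsequences freely. Let $X_n=(x_n+iy_n,z_n)\colon D_\vartheta\to\B^3$ parametrise the chamber of $\Omega_{n,k}$. Let $\beta_n\de s$ and $Q_n$ be the measure and the form from Lemma \ref{lem:min}, both of which are conformally invariant.

We first identify the weak-$*$ limit $\mu$ of $\beta_n\de s$ on $\overline{\Gamma_\vartheta}$. It is even in $\eta$ and has mass $2\vartheta$. The maps of Lemma \ref{lem:corr} satisfy $Q_n(Y_n)=\CE(Y_n)-E_{n,k}\to0$. Both $Q_n(\xi W_n,0)$ and $Q_n(0,\eta)$ are nonnegative, so the latter tends to zero. Hence the form $\int|\nabla h|^2-\int h^2\de\mu$ is nonnegative on smooth odd functions and vanishes at $h=\eta$. It follows that
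\[
\int\eta h\de\mu=\int_{D_\vartheta}\nabla\eta\cdot\nabla h=\int_{\Gamma_\vartheta}\eta h\de s
\]
for all such $h$. Thus $\mu=\de s$ away from the midpoint of the arc. The masses agree, so $\mu=\de s$.

Next we identify the limit of $X_n$. By conformality, $X_n$ has speed $\beta_n$ along $\Gamma_\vartheta$. As $\mu$ has no atoms, the maps $X_n$ are equicontinuous on $\overline{\Gamma_\vartheta}$. They converge uniformly there, weakly in $\RH^1$, and smoothly on compact subsets of $D_\vartheta$. The limit is a weakly conformal harmonic map $(x_\infty+iy_\infty,z_\infty)$, and $y_\infty=0$ because $|y_n|\le\sin\alpha$.

Passing to the limit in the weak formulation, both $x_\infty$ and $z_\infty$ satisfy $\del_\nu u=u$ on $\Gamma_\vartheta$, and $z_\infty$ satisfies the Neumann condition on $J_\vartheta$. So $q(z_\infty)=0$, and $z_\infty=c\eta$ with $c\ge0$. Conformality gives $x_\infty=\pm c\xi+c'$, and the boundary condition gives $c'=0$. Since $x_\infty\ge0$ and $x_\infty^2+z_\infty^2=1$ on the arc, we conclude that $x_\infty=\xi$ and $z_\infty=\eta$. Moreover
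\begin{equation}\label{eq:strong}
\int_{D_\vartheta}|\nabla z_n|^2=\int_{\Gamma_\vartheta}z_n^2\,\beta_n\de s\longrightarrow\int_{\Gamma_\vartheta}\eta^2\de s=\int_{D_\vartheta}|\nabla\eta|^2=|D_\vartheta| .
\end{equation}

Write $V_\vartheta=V^{\mathrm{ver}}+V^{\mathrm{hor}}$ for the parts outside and inside the cylinder $|w|=R$. Then $V^{\mathrm{ver}}$ is the average of the rotated copies of $D_\vartheta$, placed in the $xz$-plane. Let $Z$ be a vector field with compact support in the open ball. By the divergence theorem, the first variations of the two parts are
\[
\mp\frac1{2\pi}\int_0^{2\pi}\!\!\int_{-\sin\vartheta}^{\sin\vartheta}Z(Re^{i\theta},z)\cdot(e^{i\theta},0)\de z\de\theta .
\]
So $V_\vartheta$ is stationary in the open ball.

Let $V$ be a limit of $\frac1{2n}\Omega_{n,k}$. It has mass $\vartheta$ and is also stationary in the open ball. Interior convergence of $X_n$ shows that $V':=V-V^{\mathrm{ver}}$ is nonnegative. By \eqref{eq:strong}, the squared tangential gradient of $z$ has the same integral for $V$ as for $V^{\mathrm{ver}}$. Hence the planes of $V'$ are horizontal.

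Let $m$ be the weight of $V'$ minus the weight of $V^{\mathrm{hor}}$. Stationarity gives $\del_xm=\del_ym=0$ in the open ball. Outside the open cylinder $\{|w|<R,\ |z|<\sin\vartheta\}$ we have $m\ge0$. Any point of this cylinder can be moved horizontally, within the open ball, to the region $|w|>R$. So $m\ge0$ everywhere. The total mass of $m$ is zero, and therefore $V=V_\vartheta$.
\end{proof}

\section{Isoperimetric inequalities}\label{sec:iso}

Let $\Omega$ be an embedded free boundary minimal surface of genus $\gamma$, invariant under a finite reflection group $G$. It is connected and orientable. If it lies in a mirror, it is a flat disk and there is nothing to prove. Otherwise, being embedded and analytic, it meets every mirror orthogonally. Its chamber $P$ is then a compact connected surface with corners, homeomorphic to $\Omega/G$.

If $\Phi\in\RH^1(\Omega;\Sph^2)$ has mean zero on $\del\Omega$, then \eqref{eq:FL} and the variational characterisation of $\sigma_1$ give
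\begin{equation}\label{eq:test}
|\Omega|\le\sigma_1(\Omega)|\del\Omega|\le\int_\Omega|\nabla\Phi|^2 .
\end{equation}
We use two test maps. The first is invariant and is efficient when $G$ is small. It comes from the argument of Hersch \cite{Her} and Yang--Yau \cite{YY}, used for the Steklov problem in \cite{Kok}.

\begin{lemma}\label{lem:inv}
If $P$ has genus $\gamma_0$, then $|\Omega|\le8\pi|G|(\gamma_0+1)$.
\end{lemma}

\begin{proof}
Embed $P$ conformally in a closed Riemann surface of genus $\gamma_0$. By Riemann--Roch, that surface has a nonconstant holomorphic map to $\Sph^2$ of degree at most $\gamma_0+1$, and hence of energy at most $8\pi(\gamma_0+1)$. By Hersch's lemma, we can compose it with a M\"obius transformation so that it has mean zero on $P\cap\del\Omega$. Extend it from $P$ to a $G$-invariant map on $\Omega$ and apply \eqref{eq:test}.
\end{proof}

The second test map is equivariant and is efficient when $G$ is large.

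\begin{lemma}\label{lem:equiv}
If $\Omega$ is invariant under $G_n$, $n\ge3$, then $|\Omega|\le32\pi\max\big(1,\frac\gamma{n-1}\big)$.
\end{lemma}

\begin{proof}
Let $P=\Omega\cap(S\times\R)$, and colour the parts of $\del P$ on the two mirrors by $\pm$. Both colours occur because $\Omega$ is connected. We cap each component of $P\cap\del\Omega$. To a circle we attach a disk. To an arc whose ends have the same colour we attach a half-disk, with diameter of that colour. To an arc whose ends have different colours we attach a sector, with one radius of each colour.

After extending the conformal structure, we obtain a compact Riemann surface $\hat P$ with coloured boundary. Let $k$ be the number of points where the colour changes. Gluing $2n$ copies of $\hat P$ gives a closed surface of genus $\gamma$, so
\[
2-2\gamma=2n\chi(\hat P)-(n-1)k .
\]
Let $\Theta$ be the bounded harmonic function on $\hat P$ equal to $\pm\alpha$ on the boundary of colour $\pm$. The differential $\del\Theta$ extends to the double of $\hat P$ with $k$ simple poles, and by Hopf's lemma it has no zeros on $\del\hat P$. So $\Theta$ has $c=k/2-\chi(\hat P)$ critical points, counted with multiplicity. Therefore
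\begin{equation}\label{eq:crit}
\gamma=(n-1)c+1-\chi(\hat P)\ge(n-1)c .
\end{equation}

Give $\hat P$ the flat conformal metric in which $|\nabla\Theta|=1$. It has a half-strip end at each change of colour. Let $K$ be the union of the closed gradient segments of $\Theta$ which start or end at a critical point. If $c=0$, let $K$ be any one gradient line. A critical point of multiplicity $j$ has $j+1$ ascending and $j+1$ descending segments, of total length at most $2\alpha(j+1)\le4\alpha j$. So $K$ has length at most $4\alpha\max(1,c)$.

Every gradient line outside $K$ runs from $\Theta=-\alpha$ to $\Theta=\alpha$. Hence each component of $\hat P\setminus K$ is isometric to $I\times[-\alpha,\alpha]$, where $I$ is a bounded interval or a half-line. Each finite end of $I$ gives a side of length $2\alpha$ lying along $K$, and each edge of $K$ has two sides. So there are at most $4\max(1,c)$ finite ends in total.

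Let $d$ be the distance to $K$. For $\lambda\in\R$, set
\[
\Phi=\big(\sech(d+\lambda)\,e^{i\Theta},\ \tanh(d+\lambda)\big).
\]
Then $|\nabla\Phi|^2=2\sech^2(d+\lambda)$ almost everywhere. The points nearest to a given finite end contribute at most $2\alpha\int_\R2\sech^2=8\alpha$ to the energy. So the energy of $\Phi$ on $P$ is at most $32\alpha\max(1,c)$.

The map $\Phi$ sends the boundary of colour $\pm$ into $L_\pm\times\R$, so it extends equivariantly to $\Omega$, with energy at most $32\pi\max(1,c)$. Its horizontal part has mean zero on $\del\Omega$ by symmetry. The mean of its last coordinate goes from $-1$ to $1$ as $\lambda$ runs over $\R$, so it vanishes for some $\lambda$. The lemma follows from \eqref{eq:test} and \eqref{eq:crit}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:upper}]
Suppose that $|G|\le120$. Multiplying the bounds of Lemma \ref{lem:inv} for $G$ and for the trivial group gives $|\Omega|^2\le120(8\pi)^2(\gamma+1)(\gamma_0+1)$, and $8\sqrt{120}<88$.

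Otherwise, by the classification of finite reflection groups in $\R^3$, the group $G$ contains a conjugate of some $G_n$, $n>30$, with index at most two. By Lemma \ref{lem:equiv}, either $|\Omega|\le32\pi$ or $|\Omega|\le32\pi\gamma/(n-1)$. In the second case, Lemma \ref{lem:inv} gives
\[
|\Omega|^2\le\frac{32\pi\gamma}{n-1}\cdot32\pi n(\gamma_0+1)\le(33\pi)^2\,\gamma(\gamma_0+1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The upper bound is contained in Theorem \ref{thm:upper}. For the lower bound, fix $\vartheta\in(0,\pi/2)$ and let $t=\frac2\pi\tan\vartheta$. Given a large $\gamma$, let $n=\lfloor\sqrt{2\gamma/t}\rfloor$ and let $k$ be the largest odd integer not exceeding $tn$. By Proposition \ref{prop:family}, the surface $\Omega_{n,k}$ has genus at most $\gamma$, connected boundary, a chamber of genus zero, and $\sigma_1=1$. By Theorem \ref{thm:homo},
\[
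|\Omega_{n,k}|=(1+o(1))\,2n\vartheta=(1+o(1))\,\frac{2\sqrt\pi\,\vartheta}{\sqrt{\tan\vartheta}}\,\sqrt\gamma .
\]
The best choice is the root $\vartheta=0.947\ldots$ of $\sin2\vartheta=\vartheta$, which gives $c_0$.
\end{proof}

\section{First Steklov eigenvalue of the surfaces \texorpdfstring{$\Omega_{n,k}$}{}}\label{sec:sigma}

We finish the proof of Proposition \ref{prop:family} with a nodal domain argument of the kind introduced by Choe--Soret \cite{CS} and adapted to the ball in \cite{McG,GL}.

Suppose that $\sigma_1(\Omega_{n,k})<1$, and let $f$ be a first eigenfunction, viewed on $M_a$. The boundary length element of $\Omega_{n,k}$ is $\beta\de s$. By Lemma \ref{lem:min}(2) and the ground state principle, a function which is odd under a reflection in $G_n$ has Rayleigh quotient at least $1$. So the odd parts of $f$ vanish, and $f$ is $G_n$-invariant. By Lemma \ref{lem:min}(3), the part of $f|_D$ which is odd in $\eta$ vanishes too.

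As $f$ has mean zero on $\Gamma$, it changes sign on the upper half of $\Gamma$. After replacing $f$ with $-f$ if necessary, there are $\zeta_1,\zeta_2\in\Gamma$ with
\[
0<\arg\zeta_1<\arg\zeta_2,\qquad f(\zeta_1)>0>f(\zeta_2)=f(\bar\zeta_2).
\]
By Courant's nodal domain theorem for the Steklov problem (see \cite{GP}), the sets $\{f>0\}$ and $\{f<0\}$ are connected in $M_a$. A path in $\{f>0\}$ from $\zeta_1$ to $s_+\zeta_1$ must leave $\overline D$ through $\overline J$. This gives a path in $\overline D\cap\{f>0\}$ from $\zeta_1$ to $\overline J$. A path in $\{f<0\}$ from $\zeta_2$ to $\bar\zeta_2$ projects to such a path in $M_a/G_n=\overline D$. The points $\zeta_2$ and $\bar\zeta_2$ separate $\zeta_1$ from $\overline J$ in $\del D$, so the two paths meet. This is impossible, and therefore $\sigma_1(\Omega_{n,k})=1$.\qed

\end{document}
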